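\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Bc}{B^{1+\gamma}_{\infty,1}}
\newcommand{\ul}{\mathrm{ul}}

\title{On H\"older and $L^p$ wellposedness for singular SQG}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much regularity the generalized SQG equation with velocity $u=\nabla^\perp D^{\gamma-1}\theta$, $0<\gamma<1$, retains outside $L^2$-based spaces. Every datum in $C^s(\R^2)$ with $s>1+2\gamma$ has a unique local solution, which is bounded in $C^{s-\gamma}$. The loss $\gamma$ is optimal, and below $1+2\gamma$ there need not be a solution with Lipschitz velocity. In $W^{s,p}$ and $B^s_{p,q}$ the loss is exactly $\gamma|1-2/p|$, and it occurs for generic data. In particular the Kato-Ponce wellposedness theorem carries over only when $p=2$. The proofs start from a local form of Li's fractional Leibniz rule, which leads to a scale of spaces preserved by the flow.
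\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $0<\gamma<1$, $D=(-\Delta)^{1/2}$ and $A=\nabla^\perp D^{\gamma-1}$. In \cite{CCCGW}, Chae, Constantin, C\'ordoba, Gancedo and Wu proved that the generalized surface quasi-geostrophic (SQG) equation
\begin{align}\label{eq}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=A\theta,\qquad \theta(0)=\theta_0,
\end{align}
is locally wellposed in $H^m(\R^2)$ for $m\ge4$, although $u$ is $\gamma$ derivatives rougher than $\theta$. The range $H^s$, $s>2+\gamma$, is covered by Hu, Kukavica and Ziane \cite{HKZ} and by Li \cite{Li}.

For SQG itself ($\gamma=0$) there is also a H\"older theory \cite{Wu}. When $\gamma>0$, C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} constructed solutions which leave $C^{k,\beta}$ instantly. Their solutions remain in a Sobolev space close to $H^{k+\beta+1}$, so they lose only a small amount of H\"older regularity. Two questions remain. Which H\"older data have a solution at all, and how many derivatives can it lose? The Sobolev theory applies to compactly supported $C^s$ data when $s>2+\gamma$, and allows the loss of a full derivative. To our knowledge nothing better was available. Our first theorem gives the optimal loss, and the optimal threshold for solutions with Lipschitz velocity.

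By a \emph{solution} on $[0,T]$ we mean a real function in $W^{1,\infty}([0,T]\times\R^2)$ which satisfies \eqref{eq} almost everywhere. No decay is needed to define $u$; see \eqref{kernel}. Every distributional solution in $L^\infty_tW^{1,\infty}_x$ is of this kind. We write $C^s=B^s_{\infty,\infty}$.

\begin{thm}\label{thm1}
Let $0<\gamma<1$.
\begin{enumerate}
\item If $s>1+2\gamma$ and $\theta_0\in C^s(\R^2)$, then \eqref{eq} has a unique solution on some interval $[0,T]$, and
\begin{align*}
\sup_{0\le t\le T}\bigl(\|\theta(t)\|_{C^{s-\gamma}}+\|\nabla u(t)\|_\infty\bigr)\lesssim\|\theta_0\|_{C^s}.
\end{align*}
\item If $s\ge1+\gamma$, there are arbitrarily small $\theta_0\in C^s\cap L^1$ which have no solution in $L^\infty([0,T];C^\sigma)$ for any $T>0$ and $\sigma>s-\gamma$. If also $s<1+2\gamma$, these data have no solution with $\nabla u\in L^\infty([0,T]\times\R^2)$.
\end{enumerate}
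\end{thm}

In \cite{KP}, Kato and Ponce used their commutator estimate to solve the Euler equations in $W^{s,p}$, for all $1<p<\infty$ and all $s$ which make the velocity Lipschitz. The same is true for SQG \cite{Chae}. For \eqref{eq} the corresponding range is $s>1+\gamma+\frac2p$, and one may ask whether the theorem survives when $p\ne2$. We settle this question as well. For $1\le p\le\infty$ put
\begin{align*}
\ell_+=\gamma\Bigl(1-\frac2p\Bigr)_+,\qquad \ell_-=\gamma\Bigl(\frac2p-1\Bigr)_+,\qquad \ell=\ell_++\ell_-,
\end{align*}
so that $\ell=\gamma|1-\frac2p|$, and let $s_*=1+\gamma+\frac2p+\ell_+$.

\begin{thm}\label{thm2}
\underline{Case 1}: Besov data. Let $1\le p,q\le\infty$, and let $s>s_*$, or $s=s_*$ and $q=1$. For $\theta_0\in B^s_{p,q}$ there is a unique solution on $[0,T]$ with $T\gtrsim\|\theta_0\|_{B^s_{p,q}}^{-1}$, and
\begin{align*}
\sup_{0\le t\le T}\bigl(\|\theta(t)\|_{B^{s-\ell}_{p,q}}+\|\theta(t)\|_{\Bc}\bigr)\lesssim\|\theta_0\|_{B^s_{p,q}}.
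\end{align*}

\underline{Case 2}: Sobolev data. If $1<p<\infty$ and $s>s_*$, the same holds with $W^{s,p}$ and $W^{s-\ell,p}$ in place of $B^s_{p,q}$ and $B^{s-\ell}_{p,q}$.
\end{thm}

The loss $\ell$ is attained by most data. Call $\mathcal X$ an \emph{$(s,p)$-space} if it is a Banach space continuously embedded in $L^\infty$, contains $C_c^\infty$ as a dense subset, and satisfies $\|f\|_{\mathcal X}\lesssim_R\|f\|_{B^s_{p,1}}$ for $f\in C_c^\infty(B(0,R))$. For $s>2/p$, examples are $W^{s,p}$ with $1<p<\infty$, and the closure of $C_c^\infty$ in $B^s_{p,q}$ or in $B^s_{p,q}\cap L^1$. Let
\begin{align*}
Z^\sigma=B^\sigma_{p,\infty}\ \text{ if }p<2,\qquad Z^\sigma=C^{\sigma-\frac2p}\ \text{ if }p>2.
\end{align*}
In both cases $Z^\sigma$ contains $W^{\sigma,p}$ and every $B^\sigma_{p,q}$.

\begin{thm}\label{thm3}
Let $1\le p\le\infty$, $p\ne2$, $s\ge1+\frac2p+\ell$, and let $\mathcal X$ be an $(s,p)$-space. For every $\theta_0$ in a dense $G_\delta$ subset of $\mathcal X$, the following hold for all $T>0$ and $\sigma>s-\ell$.
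\begin{enumerate}
\item There is no solution in $L^\infty([0,T];Z^\sigma)$.
\item If $\theta$ is a solution in $L^\infty([0,T];\Bc)$, then $\theta(t)\notin Z^\sigma$ for every $t\in(0,T)$ when $p<2$, and for every rational $t\in(0,T)$ when $p>2$.
\end{enumerate}
\end{thm}

Since $\ell\le\gamma$, this covers the whole Kato-Ponce range.

\begin{cor}\label{cor1}
Let $1<p<\infty$ and $s>1+\gamma+\frac2p$. Every datum in $W^{s,p}$ has a local solution bounded in $W^{s,p}$ if and only if $p=2$.
\end{cor}

\begin{rem}\label{rem_sharp}
The threshold $s_*$ is sharp for solutions whose velocity is Lipschitz uniformly in time. Since $\nabla^\perp\cdot u=-D^{1+\gamma}\theta$, such solutions lie in $L^\infty_tC^{1+\gamma}$. If $p>2$ and $s_*-\gamma\le s<s_*$, Theorem \ref{thm3} with $\sigma=1+\gamma+\frac2p$ excludes them for generic data. If $p\le2$ and $s<s_*$, the initial velocity need not be Lipschitz. For $p>2$ the threshold thus lies strictly above the scaling exponent $1+\gamma+\frac2p$.
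\end{rem}

\begin{rem}
Our starting point is the method of \cite{Li}. There a fractional derivative of a product is written as explicit Leibniz terms plus a harmless remainder, and a high frequency bump is then used to show that a given explicit term cannot be discarded. For \eqref{eq} the expansion reads
\begin{align*}
D^s(u\cdot\nabla\theta)=u\cdot\nabla D^s\theta+\nabla\theta\cdot AD^s\theta+\text{terms of order at most }s.
\end{align*}
In $L^2$ the second term is removed by skew-symmetry, as in \cite{CCCGW,Li}. In other norms it has to be kept. It is dispersive, and it moves a wave of frequency $\lambda$ through the fluid with speed $\lambda^{\gamma-1}$. A wave filling a disc of radius $\lambda^{\gamma-1}$ can therefore be focused into a disc of radius $\lambda^{-1}$, which accounts for the exponent $\ell$. We prove the expansion in norms which see only the $L^2$ mass of the larger discs, and we replace the bump by a focusing wave.
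\end{rem}

\begin{rem}
Some points are left open. We do not treat $s=s_*$ with $q>1$. For $1+\gamma<s<1+2\gamma$ we do not decide whether $C^s$ data have solutions with $\nabla u\in L^1_tL^\infty_x$. For $p>2$ we obtain the full loss on a dense set of times, whereas the smaller loss in \cite{CMZ} occurs at every positive time.
\end{rem}

Theorem \ref{thm2} follows from a result without loss. Fix $\chi\in C_c^\infty(B(0,3))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,2)$. With $P_j$ the inhomogeneous Littlewood-Paley projections and $r_j=2^{-j(1-\gamma)}$, define
\begin{align*}
N_r(f)&=\Bigl\|\,r^{-1}\bigl\|\chi\bigl(\tfrac{x-y}r\bigr)f(x)\bigr\|_{L^2_x}\Bigr\|_{L^p_y},\\
\|f\|_{Y^s_{p,q}}&=\bigl\|\bigl(2^{js}N_{r_j}(P_jf)\bigr)_{j\ge0}\bigr\|_{l^q}.
\end{align*}

\begin{thm}\label{thm4}
Let $1\le p,q\le\infty$, and let $s>s_*-\ell_-$, or $s=s_*-\ell_-$ and $q=1$. For $\theta_0\in Y^s_{p,q}$ there is a unique solution on $[0,T]$ with $T\gtrsim\|\theta_0\|_{Y^s_{p,q}}^{-1}$, and
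\begin{align*}
\sup_{0\le t\le T}\bigl(\|\theta(t)\|_{Y^s_{p,q}}+\|\theta(t)\|_{\Bc}\bigr)\lesssim\|\theta_0\|_{Y^s_{p,q}}.
\end{align*}
\end{thm}

Several of our tools have well-known antecedents. The exponent $\ell$ is the sharp $L^p$ loss for the constant coefficient multiplier $e^{i|\xi|^\gamma}$ in the plane \cite{FS,Mi}. Summation over cubes whose size follows the group velocity was used for quasilinear Schr\"odinger equations by Marzuola, Metcalfe and Tataru \cite{MMT}. Smith \cite{Sm} introduced an invariant substitute for $L^1$ in the case of wave propagators. The dispersive term above also drives the illposedness results of \cite{CMZ}, and those of Chae, Jeong and Oh \cite{CJO} for still more singular velocities. Illposedness of \eqref{eq} in a range of $H^s$ below $2+\gamma$ is shown in \cite{CLM}.

Section 2 fixes notation and records the basic embeddings. Section 3 contains the local Leibniz rule and the energy estimate. Theorem \ref{thm4} and the Besov case of Theorem \ref{thm2} are proved in Section 4, and the Sobolev case in Section 5. The negative results are proved in Section 6.

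\section{Notation and preliminaries}

We write $X\lesssim Y$ for $X\le CY$, where $C$ may depend on $\gamma$ and on the indices of the spaces involved, and $X\sim Y$ for a two-sided bound. Also $\langle x\rangle=(1+|x|^2)^{1/2}$, $\xi^\perp=(-\xi_2,\xi_1)$, $\hat f(\xi)=\int fe^{-ix\cdot\xi}dx$, $J^s=(1-\Delta)^{s/2}$ and $\|f\|_{W^{s,p}}=\|J^sf\|_p$.

Let $\phi_0$ be smooth and radial, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $P_{\le j}$ have symbol $\phi_0(2^{-j}\xi)$. Put $P_0=P_{\le0}$, $P_j=P_{\le j}-P_{\le j-1}$ for $j\ge1$, and $P_j=0$ for $j<0$. We write $f_j=P_jf$, $\tilde P_j=\sum_{|k-j|\le2}P_k$ and $\|f\|_{B^s_{p,q}}=\|(2^{js}\|f_j\|_p)_j\|_{l^q}$.

The operator $A$ is given on $W^{1,\infty}$ by the absolutely convergent integral
\begin{align}\label{kernel}
Af(x)=\int\kappa(z)\bigl(f(x-z)-f(x)\bigr)dz,\qquad \kappa(z)=c_\gamma\frac{z^\perp}{|z|^{3+\gamma}}.
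\end{align}
Thus $Af$ is divergence-free and $\|Af\|_\infty\lesssim\|f\|_{W^{1,\infty}}$. Put $\kappa_0=\kappa$. For $j\ge1$ let $\kappa_j$ be the kernel of $A(P_{\le j+1}-P_{\le j-2})$, which equals $2^{j(2+\gamma)}\kappa^\circ(2^jz)$ for a fixed odd Schwartz function $\kappa^\circ$. Define $A_j$ by \eqref{kernel} with $\kappa_j$ in place of $\kappa$. Then $A_jf_j=Af_j$, and for all $j\ge0$,
\begin{align}\label{kj}
\kappa_j\text{ is odd},\qquad|\kappa_j(z)|\lesssim|z|^{-2-\gamma},\qquad\int|\kappa_j(z)|\min\Bigl(1,\frac{|z|}{r_j}\Bigr)dz\lesssim1.
\end{align}
For $j\ge1$ the last integral is $O(2^{j(\gamma-1)}/r_j)$. This is what dictates the choice of $r_j$.

The norm $N_r$ is translation invariant and increases with $|f|$. Hence $N_r(k*f)\le\|k\|_1N_r(f)$, and
\begin{align}\label{bern}
N_r(\nabla f_j)\lesssim2^jN_r(f_j),\qquad N_r(Af_j)\lesssim2^{j\gamma}N_r(f_j).
\end{align}
For $j=0$ the second bound uses that $A$ maps Schwartz functions into $L^1$. The same bounds hold in $L^\infty$, so
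\begin{align}\label{lip}
\|\theta\|_{W^{1,\infty}}+\|A\theta\|_{W^{1,\infty}}\lesssim\|\theta\|_{\Bc}.
\end{align}
Let $\mathcal Q_r$ be a grid of squares of side $r$. If $y\in Q\in\mathcal Q_r$, then $Q\subset B(y,2r)$, and $B(y,3r)$ meets a bounded number of squares. Therefore
\begin{align}\label{grid}
N_r(f)\sim\bigl\|r^{-1}\|f\|_{L^2(B(y,3r))}\bigr\|_{L^p_y}\sim r^{\frac2p-1}\bigl\|(\|f\|_{L^2(Q)})_{Q\in\mathcal Q_r}\bigr\|_{l^p}.
\end{align}
We abbreviate $\|f\|_{(j)}=N_{r_j}(f)$, and write $\|f\|_\ul$ for $N_1(f)$ with $p=\infty$.

\begin{lem}\label{lem_N}
If $0<r\le R$, then
\begin{align}\label{scales}
(R/r)^{-(1-\frac2p)_+}N_r(f)\lesssim N_R(f)\lesssim(R/r)^{(\frac2p-1)_+}N_r(f).
\end{align}
If $\hat f$ is supported in $|\xi|\le2^{j+3}$, $j\ge0$, then
\begin{align}\label{band}
2^{-j\ell_+}\|f\|_p\lesssim\|f\|_{(j)}\lesssim2^{j\ell_-}\|f\|_p,\qquad\|f\|_\infty\lesssim2^{j(\gamma+\frac{2(1-\gamma)}p)}\|f\|_{(j)}.
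\end{align}
\end{lem}

\begin{proof}
A square of side $R$ meets $O((R/r)^2)$ squares of side $r$, and each small square meets a bounded number of large ones. So \eqref{scales} follows from \eqref{grid} by comparing the $l^2$ and $l^p$ norms of $O((R/r)^2)$ numbers.

Suppose first that $j=0$. Then $f=k*f$ with $k$ Schwartz, so for unit squares
\begin{align*}
\|f\|_{L^\infty(Q)}\lesssim\sum_{Q'}\langle\operatorname{dist}(Q,Q')\rangle^{-3}\|f\|_{L^1(Q')}.
\end{align*}
Hence the $l^p$ norms of $(\|f\|_{L^m(Q)})_Q$ are comparable for all $1\le m\le\infty$. By scaling, $\|f\|_p\sim N_{2^{-j}}(f)$ for general $j$. Now use \eqref{scales} with $R/r=2^{j\gamma}$. The same comparison with $p=\infty$ gives
\begin{align*}
\|f\|_\infty\lesssim2^j\sup_{Q\in\mathcal Q_{r_j}}\|f\|_{L^2(Q)}\lesssim2^jr_j^{1-\frac2p}\|f\|_{(j)},
\end{align*}
which is the last assertion.
\end{proof}

In particular $Y^s_{2,2}=H^s$, and
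\begin{align}\label{emb}
B^s_{p,q}\hookrightarrow Y^{s-\ell_-}_{p,q}\hookrightarrow B^{s-\ell}_{p,q}.
\end{align}
Since $s_*-\ell_-=1+2\gamma+\frac{2(1-\gamma)}p$, we also get
\begin{align}\label{emb2}
Y^s_{p,q}\hookrightarrow\Bc\quad\text{under the hypotheses of Theorem \ref{thm4}.}
\end{align}

\begin{lem}\label{lem_cpt}
Let $\theta^n$ be solutions on $[0,T]$ with $\sup_{n,t}\|\theta^n(t)\|_{W^{1,\infty}}<\infty$. Then a subsequence converges locally uniformly to a solution $\theta$. If $t_n\to t$, then along this subsequence $\|\theta(t)\|\le\liminf\|\theta^n(t_n)\|$ for each Besov norm and each $Y^s_{p,q}$ norm.
\end{lem}

\begin{proof}
The equation bounds $\partial_t\theta^n$, so the Arzel\`a-Ascoli theorem applies. By \eqref{kernel} and dominated convergence, $A\theta^n\to A\theta$ pointwise and boundedly. We can therefore pass to the limit in $\partial_t\theta^n+\nabla\cdot(\theta^nA\theta^n)=0$. Finally $P_j\theta^n(t_n)\to P_j\theta(t)$ locally uniformly, and Fatou's lemma gives the last claim.
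\end{proof}

Taking $\theta^n=\theta$, we see that a bound on one of these norms for almost every $t$ holds for every $t$.

\section{Paraproduct and energy estimates}

We begin with the Leibniz rule. Its two main terms together form the linearization of $u\cdot\nabla\theta$, applied to $\theta_j$.

\begin{lem}\label{lem_leib}
Let $\theta\in\Bc$, $u=A\theta$ and $K=\|\theta\|_{\Bc}$. For $j\ge0$,
\begin{align*}
P_j(u\cdot\nabla\theta)=u\cdot\nabla\theta_j+\nabla\theta\cdot A\theta_j+R_j,\qquad\|R_j\|_{(j)}\lesssim K\sum_{k\ge j-4}\|\theta_k\|_{(j)}.
\end{align*}
\end{lem}

\begin{proof}
If $j\le4$, write the left side as $P_j\nabla\cdot(u\theta)$ and estimate the three terms separately by \eqref{bern} and \eqref{lip}. Let $j\ge5$. Put $\theta^\flat=P_{\le j-4}\theta$ and $\theta^\sharp=\theta-\theta^\flat$, and split $u$ in the same way. Summing over dyadic blocks gives
\begin{align}\label{four}
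\|\nabla u^\flat\|_\infty+2^j\|u^\sharp\|_\infty+2^{j(\gamma-1)}\|\nabla^2\theta^\flat\|_\infty+2^{j\gamma}\|\nabla\theta^\sharp\|_\infty\lesssim K.
\end{align}
If $k_j$ is the kernel of $P_j$, then $|[P_j,g]f|\le\|\nabla g\|_\infty\,|zk_j|*|f|$. Hence
\begin{align}\label{com}
\|[P_j,g]f\|_{(j)}\lesssim2^{-j}\|\nabla g\|_\infty\|f\|_{(j)}.
\end{align}
The piece $P_j(u^\flat\cdot\nabla\theta^\flat)$ vanishes, and three pieces remain.

\texttt{Low-high piece}. Only $\tilde P_j\theta$ contributes, so
\begin{align*}
P_j(u^\flat\cdot\nabla\theta^\sharp)=u\cdot\nabla\theta_j-u^\sharp\cdot\nabla\theta_j+[P_j,u^\flat]\cdot\nabla\tilde P_j\theta.
\end{align*}

\texttt{High-low piece}. In the same way,
\begin{align*}
P_j(u^\sharp\cdot\nabla\theta^\flat)=\nabla\theta\cdot A\theta_j-\nabla\theta^\sharp\cdot A\theta_j+[P_j,\nabla\theta^\flat]\cdot A\tilde P_j\theta.
\end{align*}
By \eqref{bern}, \eqref{four} and \eqref{com}, the last two terms in each of these identities have norm $\lesssim K\sum_{|k-j|\le2}\|\theta_k\|_{(j)}$.

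\texttt{High-high piece}. Since $\nabla\cdot u^\sharp=0$,
\begin{align*}
\|P_j(u^\sharp\cdot\nabla\theta^\sharp)\|_{(j)}\lesssim2^j\|u^\sharp\|_\infty\|\theta^\sharp\|_{(j)}\lesssim K\sum_{k\ge j-3}\|\theta_k\|_{(j)}.
\end{align*}
This completes the proof.
\end{proof}

Next let $u\in L^\infty([0,T]\times\R^2)$ be divergence-free, let $g\in L^\infty([0,T];B^\gamma_{\infty,1})$ be a vector field, and set
\begin{align*}
L_j=\partial_t+u\cdot\nabla+g\cdot A_j.
\end{align*}
The following lemma is a version of the skew-symmetry argument of \cite{CCCGW}.

\begin{lem}\label{lem_en}
If $w$ is real, Lipschitz and compactly supported on $[0,T]\times\R^2$, then for almost every $t$,
\begin{align*}
\Bigl|\frac d{dt}\|w\|_2\Bigr|\le\|L_jw\|_2+C\|g\|_{B^\gamma_{\infty,1}}\|w\|_2.
\end{align*}
\end{lem}

\begin{proof}
We have $\int w\,u\cdot\nabla w=0$. As $\kappa_j$ is odd,
\begin{align*}
\int w\,g\cdot A_jw=\frac12\iint\kappa_j(z)\cdot\bigl(g(x)-g(x-z)\bigr)w(x)w(x-z)\,dxdz.
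\end{align*}
By \eqref{kj} this is bounded by a constant times
\begin{align*}
\|w\|_2^2\sum_{k\ge0}\|g_k\|_\infty\int\frac{\min(1,2^k|z|)}{|z|^{2+\gamma}}dz\lesssim\|w\|_2^2\|g\|_{B^\gamma_{\infty,1}}.
\end{align*}
The claim follows on computing $\frac d{dt}\|w\|_2^2$.
\end{proof}

\begin{prop}\label{prop_lin}
Let $j\ge0$ and let $v\in W^{1,\infty}([0,T]\times\R^2)$ be real. If $\nabla u$ is bounded, then with $U=\|\nabla u\|_\infty$,
\begin{align*}
\|v(t)\|_{(j)}\le\|v(0)\|_{(j)}+\int_0^t\Bigl(C\bigl(U+\|g\|_{B^\gamma_{\infty,1}}\bigr)\|v\|_{(j)}+\|L_jv\|_{(j)}\Bigr)d\tau.
\end{align*}
For $j=0$ this also holds with $U=\|u\|_\infty$, and then $\nabla u$ need not be bounded.
\end{prop}

\begin{proof}
Let $\Phi(t,y)$ be the flow of $u$ and put $r=r_j$. For fixed $y$ let
\begin{align*}
\zeta(t,x)=\chi\Bigl(\frac{x-\Phi(t,y)}r\Bigr),\qquad B=B(\Phi(t,y),3r).
\end{align*}
Then
\begin{align*}
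L_j(\zeta v)=\zeta L_jv+(\partial_t\zeta+u\cdot\nabla\zeta)v+g\cdot[A_j,\zeta]v.
\end{align*}
Since $|u(t,x)-u(t,\Phi(t,y))|\le3rU$ on $B$, we have $|\partial_t\zeta+u\cdot\nabla\zeta|\lesssim U1_B$. Moreover
\begin{align*}
[A_j,\zeta]v(x)&=\int\kappa_j(z)\bigl(\zeta(x-z)-\zeta(x)\bigr)v(x-z)dz,\\
|\zeta(x-z)-\zeta(x)|&\lesssim\min(1,|z|/r)\bigl(1_B(x-z)+1_B(x)\bigr),
\end{align*}
and so
\begin{align*}
\|[A_j,\zeta]v\|_2\lesssim\int|\kappa_j(z)|\min(1,|z|/r)\bigl(\|v\|_{L^2(B)}+\|v\|_{L^2(B-z)}\bigr)dz.
\end{align*}
Apply Lemma \ref{lem_en} to $w=\zeta v$, integrate in time, divide by $r$ and take the $L^p_y$ norm. The map $y\mapsto\Phi(t,y)$ preserves measure. Hence $r^{-1}\|\zeta v\|_2$ has $L^p_y$ norm exactly $\|v\|_{(j)}$, and likewise for $\zeta L_jv$. By \eqref{grid}, the quantity $r^{-1}\|v\|_{L^2(B-z)}$ has $L^p_y$ norm $\lesssim\|v\|_{(j)}$ for each $z$. Minkowski's inequality and \eqref{kj} now give the estimate.

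When $j=0$ we have $r=1$, and we may repeat the argument with $\Phi(t,y)=y$. In that case $|u\cdot\nabla\zeta|\lesssim\|u\|_\infty1_B$.
\end{proof}

\begin{cor}\label{cor_stab}
Let $\theta$ be a solution on $[0,T]$. Let $\tilde\theta$ be a real function in $W^{1,\infty}([0,T]\times\R^2)\cap L^\infty_t\Bc$, and put $e=\partial_t\tilde\theta+A\tilde\theta\cdot\nabla\tilde\theta$. Then $\psi=\theta-\tilde\theta$ satisfies
\begin{align*}
\sup_{[0,T]}\|\psi\|_\ul\le\Bigl(\|\psi(0)\|_\ul+\int_0^T\|e\|_\ul\,dt\Bigr)\exp\Bigl(C\int_0^T\bigl(\|\theta\|_{W^{1,\infty}}+\|\tilde\theta\|_{\Bc}\bigr)dt\Bigr).
\end{align*}
In particular, a solution in $L^\infty_t\Bc$ is the only solution with its initial datum.
\end{cor}

\begin{proof}
We have $\partial_t\psi+A\theta\cdot\nabla\psi+\nabla\tilde\theta\cdot A\psi=-e$. Use Proposition \ref{prop_lin} with $j=0$, $p=\infty$ and $U=\|A\theta\|_\infty$, and then Gronwall's inequality.
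\end{proof}

\section{Proof of Theorem \ref{thm4}}

In this section $K(t)=\|\theta(t)\|_{\Bc}$.

\begin{prop}\label{prop_apr}
Let $s\ge1$ and $1\le p,q\le\infty$. If $\theta$ is a solution in $L^\infty([0,T];Y^s_{p,q}\cap\Bc)$, then
\begin{align*}
\|\theta(t)\|_{Y^s_{p,q}}\le\|\theta_0\|_{Y^s_{p,q}}+C\int_0^tK(\tau)\|\theta(\tau)\|_{Y^s_{p,q}}d\tau.
\end{align*}
\end{prop}

\begin{proof}
By Lemma \ref{lem_leib}, $L_j\theta_j=-R_j$, where $g=\nabla\theta$. Proposition \ref{prop_lin} and \eqref{lip} give
\begin{align*}
\|\theta_j(t)\|_{(j)}\le\|\theta_j(0)\|_{(j)}+C\int_0^tK\sum_{k\ge j-4}\|\theta_k\|_{(j)}d\tau.
\end{align*}
Let $\nu=(1-\gamma)(\frac2p-1)_+$, so that $\nu<1\le s$. By \eqref{scales}, for $k\ge j-4$,
\begin{align*}
2^{js}\|\theta_k\|_{(j)}\lesssim2^{-(k-j)(s-\nu)}2^{ks}\|\theta_k\|_{(k)}.
\end{align*}
Take the $l^q_j$ norm and use Young's inequality.
\end{proof}

We use the following result of \cite{CCCGW}. For an integer $m\ge4$ and $\theta_0\in H^m$, there is a solution in $C([0,T];H^m)$, where $T$ depends only on $m$, $\gamma$ and an upper bound for $\|\theta_0\|_{H^m}$.

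\begin{lem}\label{lem_sch}
If $\theta_0\in\mathcal S(\R^2)$, there are $T^*\in(0,\infty]$ and a smooth solution on $[0,T^*)$ which is bounded in $\mathcal S$ on compact time intervals. If $T^*<\infty$, then $\int_0^{T^*}K\,dt=\infty$. Compact support is preserved.
\end{lem}

\begin{proof}
Let $[0,T_m)$ be the maximal interval of the $H^m$ solution. These solutions agree by Corollary \ref{cor_stab}. Proposition \ref{prop_apr} with $p=q=2$ shows that $T_m<\infty$ forces $\int_0^{T_m}K\,dt=\infty$. Since $K\lesssim\|\theta\|_{H^4}$, we get $T_m=T_4=:T^*$ for all $m$. On compact subintervals, $u$ and all its derivatives are therefore bounded. The other claims follow from $\theta(t,\Phi(t,y))=\theta_0(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Write $Y=Y^s_{p,q}$. By \eqref{emb2}, $\theta_0$ is bounded and Lipschitz. Choose a real $\omega\in\mathcal S$ with $\omega(0)=1$ and $\hat\omega$ supported in $|\xi|\le1/4$. Put
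\begin{align*}
\theta_0^n=\omega(\cdot/n)P_{\le n}\theta_0\in\mathcal S.
\end{align*}
Then $\theta_0^n\to\theta_0$ locally uniformly. We have $P_j\theta^n_0=P_j(\omega(\cdot/n)P_{\le n}\tilde P_j\theta_0)$, so \eqref{scales} gives $\|\theta_0^n\|_Y\lesssim\|\theta_0\|_Y$.

Let $\theta^n$ be the solution from Lemma \ref{lem_sch}, with lifespan $T_n^*$. It is locally bounded in time with values in $Y$, by \eqref{emb}. Proposition \ref{prop_apr} and \eqref{emb2} yield
\begin{align*}
\|\theta^n(t)\|_Y\le C\|\theta_0\|_Y+C\int_0^t\|\theta^n\|_Y^2\,d\tau.
\end{align*}
Let $T=c\|\theta_0\|_Y^{-1}$ with $c$ small. Then $\|\theta^n(t)\|_Y\lesssim\|\theta_0\|_Y$ for $t\le T$, $t<T_n^*$. By \eqref{emb2} and Lemma \ref{lem_sch}, $T^*_n>T$. Lemma \ref{lem_cpt} now produces a solution on $[0,T]$ with the stated bound. It is unique by Corollary \ref{cor_stab}.
\end{proof}

Case 1 of Theorem \ref{thm2} follows from Theorem \ref{thm4} in $Y^{s-\ell_-}_{p,q}$, together with \eqref{emb}. Taking $p=q=\infty$ and using \eqref{lip}, we obtain Theorem \ref{thm1}(1).

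\section{Refined embeddings for Sobolev spaces}

Passing through Besov spaces would cost an arbitrarily small extra amount of regularity in $W^{s,p}$. The next proposition avoids this, and together with Theorem \ref{thm4} it proves Case 2 of Theorem \ref{thm2}. Its proof follows the endpoint arguments for strongly singular multipliers in \cite{FS,PRS}.

\begin{prop}
If $1<p<\infty$, then $W^{s,p}\hookrightarrow Y^{s-\ell_-}_{p,p}\hookrightarrow W^{s-\ell,p}$.
\end{prop}

\begin{proof}
Let $E_p$ be the space of sequences $F=(F^j)_{j\ge0}$ of functions, normed by
\begin{align*}
\|F\|_{E_p}^p=\sum_j\sum_{Q\in\mathcal Q_{r_j}}|Q|\Bigl(\frac1{|Q|}\int_Q|F^j|^2\Bigr)^{p/2},
\end{align*}
with the usual change for $p=\infty$. By \eqref{grid}, this norm is comparable to $\|(\|F^j\|_{(j)})_j\|_{l^p}$. Rescaling each $Q$ identifies $E_p$ with an $L^p$ space of $L^2([0,1]^2)$-valued functions, on a measure space which does not depend on $p$. For finitely many nonzero $F^j$ put
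\begin{align*}
S_zF=\sum_j2^{-j\gamma z}\tilde P_jF^j.
\end{align*}
If $\operatorname{Re}z=0$, then $S_z:E_2\to L^2$ is uniformly bounded, by Plancherel's theorem.

Let $\operatorname{Re}z=1$ and $\|F\|_{E_\infty}\le1$, and let $I$ be a square of side $d$. The mean of $|\tilde P_jF^j|$ over $I$ is $\lesssim1+r_j/d$. By \eqref{band} with $p=\infty$, we also have $\|\nabla\tilde P_jF^j\|_\infty\lesssim2^{j(1+\gamma)}$. The mean oscillation of $S_zF$ on $I$ is thus at most a constant times
\begin{align*}
\sum_{2^jd\ge1}\Bigl(2^{-j\gamma}+\frac1{2^jd}\Bigr)+\sum_{2^jd<1}2^jd\lesssim1.
\end{align*}
So $S_z:E_\infty\to\mathrm{BMO}$ is uniformly bounded. Analytic interpolation between $L^2$ and BMO \cite{FS}, at $z=1-\frac2p$, gives
\begin{align}\label{syn}
\Bigl\|\sum_j2^{-j\ell}\tilde P_jF^j\Bigr\|_p\lesssim\|F\|_{E_p},\qquad2\le p<\infty.
\end{align}

\underline{Case $p\ge2$}. Taking $F^j=2^{j\ell}J^{s-\ell}f_j$ in \eqref{syn} shows that $Y^s_{p,p}\hookrightarrow W^{s-\ell,p}$. The other embedding follows from $W^{s,p}\hookrightarrow B^s_{p,p}$ and \eqref{emb}.

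\underline{Case $p<2$}. The exponents $p$ and $p'$ give the same $\ell$. The dual of \eqref{syn} is therefore $\|(2^{-j\ell}\tilde P_jg)_j\|_{E_p}\lesssim\|g\|_p$. Take $g=J^sf$ and write $f_j=J^{-s}P_j\tilde P_jg$. This gives $W^{s,p}\hookrightarrow Y^{s-\ell}_{p,p}$. The other embedding follows from \eqref{emb} and $B^{s-\ell}_{p,p}\hookrightarrow W^{s-\ell,p}$.
\end{proof}

\section{Counterexamples}

We first construct a wave which focuses at a prescribed time. Let $\bar\theta$ be a smooth, compactly supported solution on $[0,T]$ with $\bar\theta(0)\not\equiv0$. Put $\bar u=A\bar\theta$ and
\begin{align*}
\mathcal D=\partial_t+\bar u\cdot\nabla,\qquad L=\mathcal D+\nabla\bar\theta\cdot A.
\end{align*}
In the next two propositions the constants may depend on $\bar\theta$ and $T$, but not on $\lambda$.

\begin{prop}\label{prop_wave}
Let $t_*\in[0,T]$. For all large $\lambda$ there is a real smooth function $f$ on $[0,T]\times\R^2$, supported in a compact set independent of $\lambda$, such that for $t\in[0,T]$ and $\sigma\in\R$,
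\begin{align}
&\|f(t)\|_2\sim\lambda^{-1},\qquad\|Lf(t)\|_2\lesssim\lambda^{\gamma-2},\label{w1}\\
&\|f(t)\|_{B^\sigma_{m,1}}\lesssim\lambda^{\sigma-\frac2m}\langle\lambda^\gamma(t-t_*)\rangle^{-(1-\frac2m)},&&2\le m\le\infty,\label{w2}\\
&\|f(t_*)\|_{B^\sigma_{m,1}}\lesssim\lambda^{\sigma-\frac2m},&&1\le m\le\infty.\label{w3}
\end{align}
\end{prop}

\begin{proof}
\underline{Step 1}: The phase. Put $h=\lambda^{\gamma-1}$ and $g=\nabla\bar\theta(t_*)$. Choose $x_0$ with $g(x_0)\ne0$, and let $\eta_0=g(x_0)/|g(x_0)|$. We write $\mathcal O(\mu)$ for a function of $(t,x,\eta)$ whose $(x,\eta)$-derivatives of every order $\alpha\ge0$ are bounded by $C_\alpha\mu$ for $t\in[0,T]$, $x\in\R^2$ and $|\eta-\eta_0|\le1/2$.

Let $y(t,x)$ solve $\mathcal Dy=0$, $y(t_*,x)=x$, and let $G=(\partial y/\partial x)^T$. Then $\det G=1$, the matrices $G^{\pm1}$ are $\mathcal O(1)$, and $\nabla\bar\theta=Gg(y)$. Define
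\begin{align*}
a(t,x,\xi)=\nabla\bar\theta(t,x)\cdot\xi^\perp|\xi|^{\gamma-1}.
\end{align*}
Because $\det G=1$,
\begin{align}\label{area}
a(t,x,G\eta)=(g(y)\cdot\eta^\perp)\,|G\eta|^{\gamma-1}.
\end{align}
Set $\Sigma^0=\eta\cdot(y-x_0)$, so that $\nabla_x\Sigma^0=G\eta$. Define inductively
\begin{align*}
\mathcal D\Sigma^n=-h\,a(t,x,\nabla_x\Sigma^{n-1}),\qquad\Sigma^n(t_*)=\eta\cdot(x-x_0).
\end{align*}
If $\mathcal Dw=\mathcal O(\mu)$ and $w(t_*)=0$, then $w=\mathcal O(\mu)$. By induction, for small $h$ we have $|\nabla_x\Sigma^n|\sim1$ and $\Sigma^n-\Sigma^{n-1}=\mathcal O(h^n)$. Fix $n\ge1/(1-\gamma)$ and put $\Sigma=\Sigma^n$. Since $\lambda h^n\le1$,
\begin{align}\label{eik}
\lambda\bigl(\mathcal D\Sigma+h\,a(t,x,\nabla_x\Sigma)\bigr)=\mathcal O(h),\qquad\nabla_x\Sigma=G\eta+\mathcal O(h).
\end{align}
With a small $\delta>0$ to be fixed in Step 2, let
\begin{align*}
b=\chi\Bigl(\frac{y-x_0}\delta\Bigr)\chi\Bigl(\frac{\eta-\eta_0}\delta\Bigr),\qquad\phi=\int b\,e^{i\lambda\Sigma}d\eta,\qquad f=\operatorname{Re}\phi.
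\end{align*}
Note that $\mathcal Db=0$. Also $\phi(t_*,x)=\chi(\frac{x-x_0}\delta)H(\lambda(x-x_0))$, where $H\in\mathcal S$ and $H(0)>0$. Hence
\begin{align}\label{focus}
\|f(t_*)\|_m\sim\lambda^{-2/m},\qquad1\le m\le\infty.
\end{align}

\underline{Step 2}: Dispersion. Integrate the equation for $\Sigma$ along the trajectory of $\bar u$ through $(t,x)$, on which $y$ is constant. By \eqref{area},
\begin{align*}
\Sigma=\eta\cdot(y-x_0)-h(t-t_*)\Psi,\qquad\Psi=(g(y)\cdot\eta^\perp)\,\beta(t,y,\eta)+\mathcal O(h).
\end{align*}
Here $\beta$ is the mean of $|G\eta|^{\gamma-1}$ along the trajectory between the times $t_*$ and $t$. It is positive, and homogeneous of degree $\gamma-1$ in $\eta$.

Take $y=x_0$, and use orthonormal coordinates in which $\eta_0=(0,1)$. The main term of $\Psi$ is then $\pm|g(x_0)|\eta_1\beta$. At $\eta_0$ we have $\partial_2^2(\eta_1\beta)=0$ and $\partial_1\partial_2(\eta_1\beta)=(\gamma-1)\beta$. So the Hessian of the main term has determinant
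\begin{align*}
-(1-\gamma)^2|g(x_0)|^2\beta^2<0\qquad\text{for every }t\in[0,T].
\end{align*}
By continuity and compactness we can fix $\delta<1/6$ so that, for small $h$,
\begin{align*}
|\nabla_\eta\Psi(\eta)-\nabla_\eta\Psi(\eta')|\gtrsim|\eta-\eta'|
\end{align*}
whenever $|y-x_0|\le3\delta$ and $\eta,\eta'$ lie in the closed disc $\Omega=\bar B(\eta_0,3\delta)$.

Let $\mu=\lambda^\gamma|t-t_*|\ge1$, and write $\lambda\Sigma=\mu\Theta$. Then $\Theta$ differs from $\pm\Psi$ by a linear function of $\eta$, so its $\eta$-derivatives of order at least two are bounded. If $\eta_*$ minimizes $|\nabla_\eta\Theta|$ on $\Omega$, then
\begin{align*}
2|\nabla_\eta\Theta(\eta)|\ge|\nabla_\eta\Theta(\eta)-\nabla_\eta\Theta(\eta_*)|\gtrsim|\eta-\eta_*|\qquad\text{on }\Omega.
\end{align*}
Split the integral defining $\phi$ smoothly at $|\eta-\eta_*|\sim\mu^{-1/2}$. The inner part is $O(\mu^{-1})$. Two integrations by parts bound the outer part by
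\begin{align*}
C\int_{|\eta-\eta_*|\ge\mu^{-1/2}}\mu^{-2}|\eta-\eta_*|^{-4}d\eta\lesssim\mu^{-1}.
\end{align*}
The case $\mu\le1$ is trivial, and we conclude that
\begin{align}\label{disp}
\|\phi(t)\|_\infty\lesssim\langle\lambda^\gamma(t-t_*)\rangle^{-1}.
\end{align}

\underline{Step 3}: Integration by parts in $x$. Let $c=\mathcal O(1)$ be supported where $\eta\in\Omega$ and $x$ lies in a fixed compact set. By \eqref{eik}, the $x$-gradient of $\Sigma(\eta)-\Sigma(\eta')$ has length $\gtrsim|\eta-\eta'|$, and its higher $x$-derivatives are $O(|\eta-\eta'|)$. Expanding the square and integrating by parts three times, we get
\begin{align}\label{L2}
\Bigl\|\int c\,e^{i\lambda\Sigma}d\eta\Bigr\|_{L^2_x}^2\lesssim\iint_{\Omega\times\Omega}\langle\lambda(\eta-\eta')\rangle^{-3}d\eta d\eta'\lesssim\lambda^{-2}.
\end{align}
Choose $\Lambda$ with $2/\Lambda\le|\nabla_x\Sigma|\le\Lambda/2$. Choose a real radial $\rho\in C_c^\infty(\R^2\setminus\{0\})$ which equals $1$ for $1/\Lambda\le|\xi|\le\Lambda$, and let $\Pi$ be the multiplier with symbol $\rho(\xi/\lambda)$. Where $\rho(\xi/\lambda)\ne1$ we have $|\lambda\nabla_x\Sigma-\xi|\gtrsim\lambda+|\xi|$. Repeated integration by parts in $\hat\phi$ and in its derivatives gives
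\begin{align}\label{freq}
\phi-\Pi\phi=O(\lambda^{-M})\quad\text{in every Schwartz seminorm, for every }M.
\end{align}
Now \eqref{w2} follows from \eqref{disp}, \eqref{L2}, \eqref{freq} and H\"older's inequality. Likewise \eqref{w3} follows from \eqref{focus} and \eqref{freq}.

\underline{Step 4}: The residual. Let $k\in\mathcal S$ satisfy $\hat k(\xi)=i\xi^\perp|\xi|^{\gamma-1}\rho(\xi)$. Suppressing $t$ and $\eta$, we have
\begin{align*}
A\Pi(be^{i\lambda\Sigma})(x)=\lambda^\gamma e^{i\lambda\Sigma(x)}F(x,1/\lambda),
\end{align*}
where
\begin{align*}
F(x,\varepsilon)=\int k(z)\,b(x-\varepsilon z)\exp\Bigl(-i\int_0^1z\cdot\nabla_x\Sigma(x-\tau\varepsilon z)\,d\tau\Bigr)dz.
\end{align*}
Differentiation under the integral shows that $\partial_\varepsilon F=\mathcal O(1)$, uniformly for $0\le\varepsilon\le1$. Hence $F(x,1/\lambda)=b\,\hat k(\nabla_x\Sigma)+\mathcal O(1/\lambda)$. Using $\lambda^\gamma=\lambda h$, $\mathcal Db=0$ and \eqref{eik}, we find
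\begin{align*}
(\mathcal D+\nabla\bar\theta\cdot A\Pi)(be^{i\lambda\Sigma})
&=e^{i\lambda\Sigma}\Bigl(i\lambda b\bigl(\mathcal D\Sigma+h\,a(t,x,\nabla_x\Sigma)\bigr)+\nabla\bar\theta\cdot\mathcal O(h)\Bigr)\\
&=h\,c\,e^{i\lambda\Sigma},
\end{align*}
with $c$ as in Step 3. By \eqref{L2} and \eqref{freq}, $\|L\phi\|_2\lesssim h\lambda^{-1}$. As $L$ commutes with taking real parts, this is the second bound in \eqref{w1}. Finally, Lemma \ref{lem_en} with $j=0$ and \eqref{focus} give
\begin{align*}
\|f(t)\|_2\ge e^{-CT}\|f(t_*)\|_2-Ch\lambda^{-1}\gtrsim\lambda^{-1}
\end{align*}
for large $\lambda$. The matching upper bound is \eqref{L2}.
\end{proof}

From now on $p$, $s$ and $\mathcal X$ are as in Theorem \ref{thm3}. For $\sigma>s-\ell$ we have $\sigma-\frac2p>1$, and so $Z^\sigma\hookrightarrow W^{1,\infty}$. Given $0<\tau\le T$, let
\begin{align*}
I(\tau,T)=[\tau,T]\ \text{ if }p<2,\qquad I(\tau,T)=\{T\}\ \text{ if }p>2.
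\end{align*}

\begin{prop}\label{prop_infl}
Let $\bar\theta$ be as above and let $\sigma>s-\ell$. There are data $\theta_0^\lambda\in C_c^\infty$, converging to $\bar\theta(0)$ in $\mathcal X$ as $\lambda\to\infty$, with the following property. If $\theta^\lambda$ are solutions on $[0,T]$ with these data, and $\sup_{\lambda,t}\|\theta^\lambda(t)\|_{W^{1,\infty}}<\infty$, then
\begin{align*}
\inf_{t\in I(\tau,T)}\|\theta^\lambda(t)\|_{Z^\sigma}\to\infty\qquad\text{for each }\tau\in(0,T].
\end{align*}
\end{prop}

\begin{proof}
Fix $s'$ with $s<s'<\sigma+\ell$. Let $f$ be given by Proposition \ref{prop_wave}, with $t_*=0$ if $p<2$ and $t_*=T$ if $p>2$. Put
\begin{align*}
\epsilon=\lambda^{-s'+\frac2p+\ell_+},\qquad\tilde\theta=\bar\theta+\epsilon f,\qquad\theta_0^\lambda=\tilde\theta(0).
\end{align*}
By \eqref{w3} if $p<2$, and by \eqref{w2} if $p>2$, we have $\|\epsilon f(0)\|_{B^s_{p,1}}\lesssim\lambda^{s-s'}$. Thus $\theta_0^\lambda\to\bar\theta(0)$ in $\mathcal X$.

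The assumption $s\ge1+\frac2p+\ell$ gives $\epsilon\lambda\le\lambda^{s-s'}$. Since
\begin{align*}
\int_0^T\langle\lambda^\gamma(t-t_*)\rangle^{-1}dt\lesssim\lambda^{-\gamma}\log\lambda,
\end{align*}
the estimate \eqref{w2} with $m=\infty$ yields
\begin{align*}
\int_0^T\|\tilde\theta\|_{\Bc}dt\lesssim1+\epsilon\lambda\log\lambda\lesssim1.
\end{align*}
The residual of $\tilde\theta$ is $e=\epsilon Lf+\epsilon^2Af\cdot\nabla f$. By \eqref{w2}, $\|Af\|_2\lesssim\lambda^{\gamma-1}$ and $\|\nabla f\|_\infty\lesssim\lambda\langle\lambda^\gamma(t-t_*)\rangle^{-1}$. Together with \eqref{w1} this gives
\begin{align*}
\int_0^T\|e\|_2\,dt\lesssim\epsilon\lambda^{-1}\bigl(\lambda^{\gamma-1}+\epsilon\lambda\log\lambda\bigr)=o(\epsilon\lambda^{-1}).
\end{align*}
By Corollary \ref{cor_stab}, $\sup_t\|\theta^\lambda-\tilde\theta\|_\ul=o(\epsilon\lambda^{-1})$. Recall that $f$ is supported in a fixed compact set. For large $\lambda$ and all $t\in[0,T]$, \eqref{w1} therefore implies
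\begin{align}\label{pair}
\int(\theta^\lambda-\bar\theta)f\,dx\ge\epsilon\|f\|_2^2-o(\epsilon\lambda^{-2})\gtrsim\epsilon\lambda^{-2}.
\end{align}
We bound the left side from above by duality, for $t\in I(\tau,T)$.

\underline{Case $p<2$}. Here $t-t_*\ge\tau$, and \eqref{w2} gives
\begin{align*}
\|f(t)\|_{B^{-\sigma}_{p',1}}\lesssim_\tau\lambda^{-\sigma-\frac2{p'}-\ell},\qquad\text{while}\quad\epsilon\lambda^{-2}=\lambda^{-s'-\frac2{p'}}.
\end{align*}

\underline{Case $p>2$}. Here $t=t_*$, and \eqref{w3} gives
\begin{align*}
\|f(t)\|_{B^{2/p-\sigma}_{1,1}}\lesssim\lambda^{\frac2p-\sigma-2},\qquad\text{while}\quad\epsilon\lambda^{-2}=\lambda^{-s'+\frac2p+\ell-2}.
\end{align*}

In both cases \eqref{pair} shows that $\|\theta^\lambda(t)-\bar\theta(t)\|_{Z^\sigma}\gtrsim_\tau\lambda^{\sigma+\ell-s'}$. The exponent is positive, and $\bar\theta$ is bounded in $Z^\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
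Let $\sigma>s-\ell$ and $0<\tau\le T$ be rational, and let $M\in\mathbb N$. We define two subsets of $\mathcal X$.
\begin{itemize}
\item $\mathcal F_1$ consists of the data having a solution on $[0,T]$ with $\|\theta(t)\|_{Z^\sigma}\le M$ for all $t$.
\item $\mathcal F_2$ consists of the data having a solution on $[0,T]$ with $\|\theta(t)\|_{\Bc}\le M$ for all $t$, and $\|\theta(t)\|_{Z^\sigma}\le M$ for some $t\in I(\tau,T)$.
\end{itemize}
In both definitions the solutions are uniformly bounded in $W^{1,\infty}$. Since $\mathcal X\hookrightarrow L^\infty$, Lemma \ref{lem_cpt} shows that both sets are closed.

Suppose that one of them has nonempty interior. The interior then contains a nonzero $\bar\theta_0\in C_c^\infty$. Let $\bar\theta$ be its solution from Lemma \ref{lem_sch}, with lifespan $T^*$. The data of Proposition \ref{prop_infl} will belong to the set for large $\lambda$.

For $\mathcal F_1$, apply that proposition on $[0,T']$ with $0<T'<\min(T,T^*)$. It gives solutions whose $Z^\sigma$ norm at time $T'$ exceeds $M$, which is a contradiction.

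For $\mathcal F_2$, Corollary \ref{cor_stab} shows that $\bar\theta$ agrees with a solution bounded in $\Bc$ on $[0,T]$, as long as both exist. Hence $T^*>T$ by Lemma \ref{lem_sch}. Proposition \ref{prop_infl} on $[0,T]$ again gives a contradiction.

All these countably many sets are thus closed and nowhere dense. By Baire's theorem the complement of their union is a dense $G_\delta$. The spaces $Z^\sigma$ decrease with $\sigma$, and a solution may be restricted to a shorter interval. So any datum for which (1) or (2) fails lies in one of the sets.
\end{proof}

To obtain Theorem \ref{thm1}(2), take $p=\infty$, let $\mathcal X$ be the closure of $C_c^\infty$ in $C^s\cap L^1$, and use Theorem \ref{thm3}(1) and Remark \ref{rem_sharp}. Corollary \ref{cor1} follows from Theorem \ref{thm2} when $p=2$, and from Theorem \ref{thm3}(1) with $\mathcal X=W^{s,p}$ and $\sigma=s$ when $p\ne2$.

\begin{thebibliography}{99}

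\bibitem{Chae} D. Chae, The quasi-geostrophic equation in the Triebel-Lizorkin spaces, Nonlinearity 16 (2003), 479--495.

\bibitem{CCCGW} D. Chae, P. Constantin, D. C\'ordoba, F. Gancedo and J. Wu, Generalized surface quasi-geostrophic equations with singular velocities, Comm. Pure Appl. Math. 65 (2012), 1037--1066.

\bibitem{CJO} D. Chae, I.-J. Jeong and S.-J. Oh, Illposedness via degenerate dispersion for generalized surface quasi-geostrophic equations with singular velocities, preprint, 2023.

\bibitem{CLM} D. C\'ordoba, J. Lucas-Manch\'on and L. Mart\'inez-Zoroa, Strong ill-posedness and non-existence in Sobolev spaces for generalized-SQG, preprint, 2025.

\bibitem{CMZ} D. C\'ordoba and L. Mart\'inez-Zoroa, Non-existence and strong ill-posedness in $C^{k,\beta}$ for the generalized surface quasi-geostrophic equation, Comm. Math. Phys. 405 (2024).

\bibitem{FS} C. Fefferman and E. M. Stein, $H^p$ spaces of several variables, Acta Math. 129 (1972), 137--193.

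\bibitem{HKZ} W. Hu, I. Kukavica and M. Ziane, Sur l'existence locale pour une \'equation de scalaires actifs, C. R. Math. Acad. Sci. Paris 353 (2015), 241--245.

\bibitem{KP} T. Kato and G. Ponce, Commutator estimates and the Euler and Navier-Stokes equations, Comm. Pure Appl. Math. 41 (1988), 891--907.

\bibitem{Li} D. Li, On Kato-Ponce and fractional Leibniz, Rev. Mat. Iberoam. 35 (2019), 23--100.

\bibitem{MMT} J. Marzuola, J. Metcalfe and D. Tataru, Quasilinear Schr\"odinger equations I: Small data and quadratic interactions, Adv. Math. 231 (2012), 1151--1172.

\bibitem{Mi} A. Miyachi, On some singular Fourier multipliers, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 28 (1981), 267--315.

\bibitem{PRS} M. Pramanik, K. Rogers and A. Seeger, A Calder\'on-Zygmund estimate with applications to generalized Radon transforms and Fourier integral operators, Studia Math. 202 (2011), 1--15.

\bibitem{Sm} H. Smith, A Hardy space for Fourier integral operators, J. Geom. Anal. 8 (1998), 629--653.

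\bibitem{Wu} J. Wu, Solutions of the 2D quasi-geostrophic equation in H\"older spaces, Nonlinear Anal. 62 (2005), 579--594.

\end{thebibliography}

\end{document}
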